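# The endpoint of Littlewood's theorem: random Dirichlet and power series in BMOA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition on the coefficients for a random series $\sum a_nX_ne^{-\lambda_ns}$ to belong almost surely to BMOA, and another for VMOA. This covers both ordinary Dirichlet series and power series. The condition is arithmetic: it is Fefferman's condition for positive coefficients, tested against averages of sets with distinct subset sums. We determine the expected BMO norm up to constants, and the answer is the same for all nondegenerate centred laws of finite variance. Consequences include a sharp endpoint Littlewood theorem for Dirichlet series and two-sided bounds for random Hankel operators with an arbitrary variance profile.

## 1. Introduction

### The problem and previous results

Littlewood's theorem says that if $\sum|a_n|^2<\infty$, then $\sum\pm a_nz^n$ belongs almost surely (a.s.) to every $H^p$ with $p<\infty$. For a general function space, the basic problem is to find its *symbol space*: the set of series whose randomization lies in it a.s.

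This was done for $H^\infty$ by Marcus and Pisier [10], for the Bloch space by Gao [7], and for Bergman spaces by Cheng, Fang and Liu [5]. Chen, Guo and Wang [3] treated the Hardy and Bergman spaces of Dirichlet series. Chen, He and Wang [4] then found the i.i.d. laws for which those answers persist.

For BMOA, the natural endpoint of the $H^p$ scale, the problem has to my knowledge remained open even for Gaussian power series. Put $\sigma_k^2=\sum_{2^k\le n<2^{k+1}}|a_n|^2$. The best previous results I know are these.

* Sledd [12] proved that $\sum k\sigma_k^2<\infty$ is sufficient and that $\sum\sigma_k^2<\infty$ is not. See also Duren [6].
* Nishry and Paquette [11] proved, for Gaussian coefficients, that $\sum_k\sup_{m\ge k}\sigma_m^2<\infty$ is sufficient. This is also necessary when $\sigma_k$ decreases. They showed that VMOA, BMOA and $H^2\cap\mathrm{Bloch}$ have different symbol spaces.
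* For Dirichlet series, Konyagin, Queffélec, Saksman and Seip [8] gave a sufficient condition for series supported on thin sets of integers.

We solve the problem in both settings, with no regularity assumption on the coefficients.

### The main theorem

Fix $0<\lambda_1<\lambda_2<\cdots$ with $\log n=O(\lambda_n)$. The choice $\lambda_n=n$ gives power series in $z=e^{-s}$. The choice $\lambda_n=\log n$, indexed by $n\ge2$, gives ordinary Dirichlet series. Constant terms play no role. Set
$$\|u\|_{\rm BMO}^2=\sup_I\frac1{|I|}\int_I|u-u_I|^2,\qquad \|F\|_*=\sup_{\sigma>0}\|F(\sigma+i\,\cdot)\|_{\rm BMO},$$
where $I\subset\mathbb R$ is an interval and $u_I$ is the mean of $u$ on $I$.

A series $F=\sum c_ne^{-\lambda_ns}$ belongs to BMOA if it converges in some half-plane, extends analytically to $\Re s>0$, and has $\|F\|_*<\infty$. Otherwise we put $\|F\|_*=\infty$. The space VMOA is the closure of the finite sums in BMOA. For $\lambda_n=n$ these are the classical spaces on the disc.

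Let $X_n$ be independent complex random variables with
$$\mathbb EX_n=0,\qquad \mathbb E|X_n|^2\le1,\qquad \mathbb E|X_n|\ge\kappa>0. \tag{1}$$
This includes Bernoulli, Steinhaus and Gaussian sequences. For $f=\sum a_ne^{-\lambda_ns}$, write $\mathcal Rf=\sum a_nX_ne^{-\lambda_ns}$.

A finite set $Q$ of indices is **dissociated** if the sums $\sum_{n\in S}\lambda_n$, $S\subset Q$, are distinct. For power series this means distinct subset sums. For ordinary Dirichlet series it means distinct subset products. Let $\mathcal W$ be the convex hull of the indicator functions of dissociated sets.

For $h>0$ let $I_j(h)=\{n:jh\le\lambda_n<(j+1)h\}$. Define
$$\Phi_h(a)^2=\sup_{w\in\mathcal W}\ \sum_{j\ge1}\Big(\sum_{n\in I_j(h)}|a_n|\sqrt{w_n}\Big)^2,$$
$$\Phi(a)=\sup_{h>0}\Phi_h(a),\qquad \mathcal N(a)=\|a\|_2+\Phi(a).$$

**Theorem 1.** *Assume (1), and let $a$ be any complex sequence.*

(i) *There are absolute constants $c,C>0$ such that*
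$$c\kappa\,\mathcal N(a)\le\mathbb E\|\mathcal Rf\|_*\le\big(\mathbb E\|\mathcal Rf\|_*^2\big)^{1/2}\le C\,\mathcal N(a).$$

(ii) *$\mathcal Rf\in\mathrm{BMOA}$ a.s. if and only if $a\in\ell^2$ and $\Phi_h(a)=O(1)$ as $h\to\infty$.*

(iii) *$\mathcal Rf\in\mathrm{VMOA}$ a.s. if and only if $a\in\ell^2$ and $\Phi_h(a)\to0$ as $h\to\infty$.*

*When the condition in (ii) or (iii) fails, the corresponding membership has probability zero.*

With $w_n\equiv1$, the condition $\Phi(a)<\infty$ would be Fefferman's criterion for $\sum|a_n|e^{-\lambda_ns}\in\mathrm{BMOA}$; see [13]. The weights measure exactly what randomization gains. Section 6 gives a dual formula for $\Phi_h$ as an infimum, so that both upper and lower bounds can be certified by exhibiting weights.

### Consequences

**Corollary 2 (ordinary Dirichlet series).** *Let $f=\sum_{n\ge2}a_nn^{-s}$.*

(a) *If $\sum n|a_n|^2<\infty$, then $\mathcal Rf\in\mathrm{VMOA}$ a.s. Equivalently, the randomization of any series in $\mathscr H^2$ is a.s. in VMOA of the half-plane $\Re s>1/2$. No positive weight $\omega_n=o(n)$ can replace $n$, even for BMOA.*

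(b) *If $|a_n|$ is nonincreasing, then $\mathcal Rf$ is a.s. in BMOA (respectively VMOA) if and only if*
$$\sum_{j\ge1}\Big(\sum_{\substack{p\ \mathrm{prime}\\ jh\le\log p<(j+1)h}}|a_p|\Big)^2$$
*is $O(1)$ (respectively $o(1)$) as $h\to\infty$. In particular, $\sum\pm n^{-1-s}$ is a.s. in $\mathrm{BMOA}\setminus\mathrm{VMOA}$.*

**Corollary 3 (the optimal dyadic condition).** *Fix $\sigma_k\ge0$. Every power series with dyadic block norms $\sigma_k$ has its randomization a.s. in BMOA if and only if $\sum\sigma_k^2<\infty$ and $k\sigma_k^2=O(1)$. The same holds for VMOA with $o(1)$ in place of $O(1)$.*

These conditions are strictly weaker than that of [11]. For example, take $\sigma_{2^m}^2=2^{-m}/m$ for $m\ge1$ and all other $\sigma_k=0$.

**Corollary 4 (random Hankel operators).** *With $\lambda_n=n$ and constants depending only on $\kappa$,*
$$\mathbb E\big\|(a_{i+j+1}X_{i+j+1})_{i,j\ge0}\big\|_{\ell^2\to\ell^2}\asymp\mathcal N(a).$$

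An upper bound in the Gaussian case was obtained in [11]. The next result answers a question posed in the arXiv version of that paper.

**Corollary 5.** *If $\mathcal Rf$ lies a.s. in a fixed norm-separable subset of BMOA, then it lies a.s. in VMOA. Hence no separable subspace of BMOA of the disc has the same symbol space as BMOA.*

### Method

The proof has three steps.

1. We express the expected supremum of a random trigonometric sum through $\mathcal W$. This rests on work of Pisier, Bourgain and Rodríguez-Piazza on Sidon sets, and I claim no priority for this auxiliary formula.
2. We apply Fernique's theorem on vector-valued Fourier series to all scales of the BMO norm at once. The interaction between scales then reduces to a maximal function at a single point.
3. We pass to arbitrary laws by showing that a random half of the coordinates retains the expected supremum, uniformly over the test functions.

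## 2. Quoted results

In Sections 2–5 all vectors lie in $\mathbb C^N$, and products of vectors are coordinatewise. The constants in $\lesssim$ and $\asymp$ are absolute. Let $g_n$ be independent standard complex Gaussians, let $\varepsilon_n$ be independent random signs, and put $e_n(t)=e^{-i\lambda_nt}$. For a vector $v$ and a bounded set $S\subset\mathbb C^N$, define
$$M(v)=\mathbb E\Big\|\sum v_ng_ne_n\Big\|_{L^\infty(\mathbb R)},\qquad \gamma(S)=\mathbb E\sup_{v\in S}\Big|\sum v_ng_n\Big|.$$
The norms $M$ and $\Phi$ depend only on the moduli of the coordinates and increase with them.

Let $q(A)$ be the largest size of a dissociated subset of $A$. Subsets of dissociated sets are dissociated, so $q(A\cup B)\le q(A)+q(B)$.

The closure of $\{(e_n(t))_{n\le N}:t\in\mathbb R\}$ in $\mathbb T^N$ is a compact abelian group. On it the $e_n$ become distinct characters, and our dissociated sets are those usually called quasi-independent. The following results therefore apply.

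**(F1) Marcus–Pisier** ([10]; see also [9, §§1–2]). We have $M(v)\asymp\mathbb E\|\sum v_n\varepsilon_ne_n\|_\infty$. If $\xi$ is a random vector with $\mathbb E|\xi_n|^2\le1$ for all $n$, then $\mathbb EM(\xi v)\lesssim M(v)$. The coordinates of $\xi$ need not be independent.

**(F2) Sidon property** (see [9, §3]). If $v$ is supported on a dissociated set, then $M(v)\gtrsim\|v\|_1$.

**(F3) Rodríguez-Piazza** (see [9, Theorem 3.4]). If $v$ is supported on $A$, then $M(v)\lesssim\sqrt{q(A)}\,\|v\|_2$.

**(F4) Bourgain** ([2, Lemma 2]; [9, Lemma 4.6]). There are absolute constants $R_0,c_0>0$ with the following property. If $Q_1,\dots,Q_m$ are disjoint dissociated sets with $|Q_{i+1}|\ge R_0|Q_i|$, then some dissociated set $Q$ satisfies $|Q\cap Q_i|\ge c_0|Q_i|$ for all $i$.

**(F5) Fernique** (see [1, §8] or [15, §7.12]). For bounded $S$,
$$\mathbb E\sup_{v\in S}\Big\|\sum v_ng_ne_n\Big\|_\infty\lesssim\gamma(S)+\sup_{v\in S}M(v).$$
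This is the theorem on Banach-space-valued Gaussian Fourier series, applied to the seminorm $x\mapsto\sup_{v\in S}|\sum v_nx_n|$.

**(F6) Talagrand's majorizing measure theorem** ([15, Chapter 2]). For bounded $T$ there are sets $T_r$ with $|T_r|\le2^{2^r}$ and
$$\sup_{u\in T}\sum_{r\ge0}2^{r/2}\operatorname{dist}_{\ell^2}(u,T_r)\lesssim\gamma(T).$$

**(F7) Talagrand's two-point inequality** ([14, Theorem 3.1.1]). Give $\{0,1\}^N$ the uniform measure. For a nonempty subset $\mathcal E$, put
$$\rho(x)=\min_{y,y'\in\mathcal E}\#\{n:x_n\notin\{y_n,y_n'\}\}.$$
Then $\mathbb E2^{\rho}\le\mathbb P(\mathcal E)^{-2}$.

## 3. An arithmetic formula for the expected supremum

Define
$$V(v)=\sup_{w\in\mathcal W}\sum|v_n|\sqrt{w_n},\qquad d_k(v)=\min_{q(A)<k}\|v1_{A^c}\|_2,\qquad D(v)=\sum_{r\ge0}2^{r/2}d_{2^r}(v).$$
Singletons are dissociated, so $d_1(v)=\|v\|_2$. Each $d_k$ is $1$-Lipschitz for the $\ell^2$ norm.

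**Proposition 6.** $M(v)\asymp D(v)\asymp V(v)$.

*Proof.* **$V\lesssim M$.** Any $w\in\mathcal W$ has the form $w_n=\mathbb P(n\in Q)$ for a random dissociated set $Q$. Put $\xi_n=1_Q(n)/\sqrt{w_n}$, with $\xi_n=0$ if $w_n=0$. Then $\mathbb E\xi_n^2\le1$. By (F2) and (F1),
$$\sum|v_n|\sqrt{w_n}=\mathbb E\|\xi v\|_1\lesssim\mathbb EM(\xi v)\lesssim M(v).$$

**$M\lesssim D$.** Let $A_r$ attain $d_{2^r}(v)$. Then $A_0$ is empty and $A_r$ contains the support of $v$ for large $r$. Put $B_r=A_r\setminus\bigcup_{i<r}A_i$. By (F3),
$$M(v)\le\sum_{r\ge1}M(v1_{B_r})\lesssim\sum_{r\ge1}2^{r/2}d_{2^{r-1}}(v)\lesssim D(v).$$

**$D\lesssim V$.** Discard the indices with $v_n=0$, and write $V=V(v)$. On the remaining finite index set, the supremum defining $V$ is attained at some $w$. Every $w_n$ is positive: otherwise, replacing $w$ by $(1-t)w+t1_{\{n\}}$ would gain $|v_n|\sqrt t-O(t)$.

Put $b_n=|v_n|/\sqrt{w_n}$. The derivative at $w$ in the direction $1_Q-w$ is nonpositive. Hence, for every dissociated $Q$,
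$$\sum_{n\in Q}b_n\le\sum_n b_nw_n=V,\qquad\text{and also}\qquad\sum_n|v_n|^2/b_n=V. \tag{2}$$

Order the indices by decreasing $b_n$. Now let $A_r$ be the longest initial segment with $q(A_r)<2^r$. Let $\beta_r$ be the largest $b_n$ outside $A_r$, or $0$ if there is none. When $\beta_r>0$, there is a dissociated set $Q_r$ of size $2^r$ on which $b_n\ge\beta_r$.

Fix an absolute integer $L\ge2$ with $2^{L-1}\ge R_0$, and restrict $r$ to one residue class modulo $L$. Remove from each $Q_r$ the earlier sets in that class. The resulting sets are disjoint, and their sizes lie in $[2^{r-1},2^r]$. So (F4) and (2) give $c_0\sum2^{r-1}\beta_r\le V$ for this class. Adding the $L$ classes,
$$\sum_{r\ge0}2^r\beta_r\lesssim V.$$

Let $m_i=\sum_{n\in A_{i+1}\setminus A_i}|v_n|^2/b_n$, so that $\sum m_i=V$. Then
$$d_{2^r}(v)\le\sum_{i\ge r}\|v1_{A_{i+1}\setminus A_i}\|_2\le\sum_{i\ge r}\sqrt{\beta_im_i}.$$
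By Cauchy–Schwarz, $D(v)\lesssim\sum_i\sqrt{2^i\beta_im_i}\lesssim V$. ∎

## 4. Random signs

Let $\mathcal A$ be the set of functions $\phi$ such that, for some $\ell>0$,
$$\operatorname{supp}\phi\subset[0,\ell],\qquad \int\phi=0,\qquad \|\phi\|_2\le\ell^{-1/2}.$$
Write $\hat\phi(\lambda)=\int\phi(x)e^{-i\lambda x}dx$ and
$$S_a=\big\{(a_n\hat\phi(\lambda_n))_n:\phi\in\mathcal A\big\}.$$
Duality in $L^2[t,t+\ell]$ gives, for any scalars $x_n$,
$$\Big\|\sum a_nx_ne_n\Big\|_{\rm BMO}=\sup_{v\in S_a}\Big\|\sum v_nx_ne_n\Big\|_\infty. \tag{3}$$

Put $\mathrm F_h(b)^2=\sum_{j\ge1}\big(\sum_{n\in I_j(h)}|b_n|\big)^2$, so that $\Phi_h(a)=\sup_{w\in\mathcal W}\mathrm F_h(a\sqrt w)$. The next lemma is a form of Fefferman's theorem [13]. We include a proof.

**Lemma 7.** $\ \sup_{\phi\in\mathcal A}\sum|b_n\hat\phi(\lambda_n)|\asymp\sup_{h>0}\mathrm F_h(b)$.

*Proof.* Both sides are unchanged when all the $\lambda_n$ are multiplied by a positive constant.

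For the upper bound we may thus take $\ell=1$. By Plancherel's theorem,
$$\sum_j\sup_{[j,j+1]}|\hat\phi|^2\le2\int_{\mathbb R}\big(|\hat\phi|^2+|\hat\phi'|^2\big)\le8\pi.$$
So the terms with $\lambda_n\ge1$ contribute at most $\sqrt{8\pi}\,\mathrm F_1(b)$. Since $\int\phi=0$, we also have $|\hat\phi(\lambda)|\le\lambda$. The terms with $2^{-k}\le\lambda_n<2^{1-k}$ therefore contribute at most $2^{1-k}\mathrm F_{2^{-k}}(b)$. Sum over $k\ge1$.

For the lower bound take $h=1$. Let $c_j\ge0$ be finitely supported, with $c_0=0$ and $\sum c_j^2=1$. For every choice of signs,
$$\phi(x)=\frac1{4\pi}1_{[0,2\pi]}(x)\sum_{k\ge1}\varepsilon_k(c_{k-1}+c_k)e^{ikx}$$
belongs to $\mathcal A$. Given $\lambda\in[j,j+1)$ with $j\ge1$, choose $k\in\{j,j+1\}$ with $|k-\lambda|\le1/2$. Then $c_{k-1}+c_k\ge c_j$ and $|\int_0^{2\pi}e^{i(k-\lambda)x}dx|\ge4$. The expected modulus of a sum with random signs is at least the modulus of any one term. Hence $\mathbb E|\hat\phi(\lambda)|\ge c_j/\pi$, and
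$$\mathbb E\sum_n|b_n\hat\phi(\lambda_n)|\ge\frac1\pi\sum_jc_j\sum_{n\in I_j(1)}|b_n|.$$
Take the supremum over $(c_j)$. ∎

**Lemma 8.** $\ \sup_{v\in S_a}M(v)\asymp\Phi(a)$ *and* $\gamma(S_a)\lesssim\|a\|_2$.

*Proof.* By Proposition 6 and Lemma 7,
$$\sup_{v\in S_a}M(v)\asymp\sup_{w\in\mathcal W}\sup_{\phi\in\mathcal A}\sum|a_n|\sqrt{w_n}\,|\hat\phi(\lambda_n)|\asymp\Phi(a).$$

The process $G=\sum a_ng_ne_n$ is stationary. Put $G^*=\sup_{\ell>0}\ell^{-1}\int_0^\ell|G|^2$. The $L^2$ maximal ergodic inequality, applied to $|G|^2$, gives
$$\mathbb E(G^*)^2\le4\,\mathbb E|G(0)|^4=8\|a\|_2^4.$$
Hence $\gamma(S_a)=\mathbb E\sup_{\phi\in\mathcal A}|\int\phi G|\le\mathbb E\sqrt{G^*}\lesssim\|a\|_2$. ∎

**Proposition 9.** $\ \mathbb E\|\sum a_n\varepsilon_ne_n\|_{\rm BMO}\asymp\mathcal N(a)$.

*Proof.* Rademacher averages are dominated by Gaussian averages, up to an absolute constant. So (3), (F5) and Lemma 8 give the upper bound.

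By (3), (F1) and Lemma 8, the expectation is $\gtrsim\sup_{v\in S_a}M(v)\gtrsim\Phi(a)$. Finally, letting $|I|\to\infty$ in the definition of the BMO norm shows that
$$\Big\|\sum c_ne_n\Big\|_{\rm BMO}\ge\|c\|_2 \tag{4}$$
for every $c$. ∎

## 5. Coefficients with only two moments

The key is the following uniform statement.

**Lemma 10.** *Let $T\subset\mathbb C^N$ be bounded, and let $\delta$ be uniform on $\{0,1\}^N$. With probability at least $9/10$,*
$$M(u)\lesssim M(\delta u)+\gamma(T)\qquad\text{for all }u\in T\text{ simultaneously.}$$

*Proof.* Fix a vector $u$ and an integer $k\ge1$. We claim that
$$\mathbb P\big(d_k(\delta u)<\tfrac12d_{32k}(u)\big)<2^{-5k}. \tag{5}$$
Suppose instead that this event $\mathcal E$ has probability at least $2^{-5k}$. By (F7) and Jensen's inequality, $\mathbb E\rho\le10k$. So some $x$ satisfies $\rho(x)+\rho(\mathbf 1-x)\le20k$.

At each index, either $x$ or $\mathbf 1-x$ equals $1$. Hence there are $y^1,\dots,y^4\in\mathcal E$ whose supports cover all indices outside a set $B$ with $|B|\le20k$. Let $A_i$ attain $d_k(y^iu)$, and put $A=B\cup A_1\cup\dots\cup A_4$. Then $q(A)<24k$, so
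$$d_{32k}(u)^2\le\|u1_{A^c}\|_2^2\le\sum_{i=1}^4d_k(y^iu)^2<d_{32k}(u)^2.$$
This contradiction proves (5).

Take $T_r$ from (F6). Apply (5) with $k=2^r$ to every point of $T_r$, for every $r\ge0$. The exceptional events have total probability at most $\sum_r2^{-4\cdot2^r}<1/10$. Suppose none occurs. For $u\in T$, compare $u$ with a nearest point of $T_r$ and use the Lipschitz property twice. This gives
$$d_{2^{r+5}}(u)\le2d_{2^r}(\delta u)+3\operatorname{dist}(u,T_r).$$
Multiply by $2^{r/2}$ and sum over $r$. The first five terms of $D(u)$ are $O(\|u\|_2)$, and $\|u\|_2\lesssim\gamma(T)$. We obtain $D(u)\lesssim D(\delta u)+\gamma(T)$. Now apply Proposition 6. ∎

**Proposition 11.** *If $\xi_n\ge0$ are independent and $\mathbb E\xi_n^2\le1$, then $\mathbb E\,\mathcal N(\xi a)^2\lesssim\mathcal N(a)^2$.*

*Proof.* Let $\xi'$ be an independent copy of $\xi$, and put $\eta_n=\max(\xi_n,\xi_n')$. Set $\delta_n=1$ if $\xi_n'>\xi_n$ and $\delta_n=0$ if $\xi_n'<\xi_n$. Break ties with independent fair coins. The pairs $(\xi_n,\xi_n')$ are independent and each is exchangeable. Therefore $\delta$ is uniform on $\{0,1\}^N$ and independent of $\eta$. Moreover,
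$$\xi\le\eta,\qquad\delta\eta\le\xi'.$$

By Lemma 8 we can choose $v=v(\xi)\in S_a$ with $\Phi(\xi a)\lesssim M(\xi v)$. Choosing from a countable dense subset makes $v$ measurable. Condition on $\eta$ and apply Lemma 10 to $T=\eta S_a=S_{\eta a}$. By Lemma 8, $\gamma(T)\lesssim\|\eta a\|_2$. So with probability at least $9/10$,
$$\Phi(\xi a)\lesssim M(\eta v)\lesssim M(\xi'v)+\|\eta a\|_2.$$

The vector $v$ is independent of $\xi'$. Hence (F1) and Lemma 8 give $\mathbb EM(\xi'v)\lesssim\Phi(a)$. Also $\mathbb E\|\eta a\|_2\le\sqrt2\|a\|_2$. By Markov's inequality, there is an absolute $C$ with
$$\mathbb P\big(\Phi(\xi a)\le C\mathcal N(a)\big)\ge\tfrac12. \tag{6}$$

Replacing $\xi_n$ by $\xi_n'$ changes $\Phi(\xi a)$ by at most $|a_n||\xi_n-\xi_n'|$. The Efron–Stein inequality therefore gives $\operatorname{Var}\Phi(\xi a)\le\|a\|_2^2$. Together with (6) and Chebyshev's inequality, this yields $\mathbb E\Phi(\xi a)^2\lesssim\mathcal N(a)^2$. Finally, $\mathbb E\|\xi a\|_2^2\le\|a\|_2^2$. ∎

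**Theorem 1(i) for finite sums.** For a finite sum $F$, convolution with the Poisson kernel shows that $\|F\|_*=\|F(i\,\cdot)\|_{\rm BMO}$.

The $X_n$ are independent and centred. Replacing them by $\varepsilon_nX_n$ therefore changes the $L^1$ and $L^2$ norms of $\|\mathcal Rf\|_*$ by a factor of at most $2$. Condition on $X$, and use Proposition 9 and Kahane's inequality. This gives
$$\mathbb E\|\mathcal Rf\|_*\gtrsim\mathbb E\,\mathcal N(|X|a),\qquad \mathbb E\|\mathcal Rf\|_*^2\lesssim\mathbb E\,\mathcal N(|X|a)^2.$$
By Jensen's inequality and monotonicity, $\mathbb E\,\mathcal N(|X|a)\ge\kappa\mathcal N(a)$. Proposition 11 supplies the upper bound. ∎

## 6. Infinite series

For $F=\sum c_ne^{-\lambda_ns}$, let $K_RF=\sum c_n(1-\lambda_n/R)_+e^{-\lambda_ns}$. We first check the standard inequalities
$$\sup_R\|K_RF\|_*\le\|F\|_*\le\liminf_{R\to\infty}\|K_RF\|_*. \tag{7}$$
We use the Bloch estimate $|F'(s)|\lesssim\|F\|_*/\Re s$. To see it, write $F'(s)$ as its mean against a smooth radial bump and integrate by parts vertically.

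Suppose $\|F\|_*<\infty$. Since $\log n=O(\lambda_n)$, the series converges absolutely in some half-plane. By the Bloch estimate, $F$ is then bounded on each half-plane $\Re s\ge\sigma>0$. The sum $K_RF$ equals the vertical convolution of $F$ with a Fejér kernel, first far to the right and then everywhere by analytic continuation. This gives the left inequality.

Suppose the lower limit in (7) is finite. Then $c\in\ell^2$ by (4), so the series converges absolutely in some half-plane. Along a sequence realizing the lower limit, the Bloch estimate makes $K_RF$ locally bounded on $\Re s>0$. By Vitali's theorem it converges locally uniformly to an extension of $F$. This gives the right inequality.

It follows from (7) that $\|\mathcal Rf\|_*$ is measurable, and that $F\in\mathrm{VMOA}$ if and only if $\|F-K_RF\|_*\to0$. Membership of $\mathcal Rf$ in either space is a tail event, so it has probability $0$ or $1$.

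**Proof of Theorem 1.** Let $a^{(R)}$ be the coefficient sequence of $K_Rf$. Then $\mathcal N(a^{(R)})\uparrow\mathcal N(a)$. Part (i) follows from the finite case, (7) and Fatou's lemma.

Apply the Paley–Zygmund inequality to $\|K_R\mathcal Rf\|_*$ and use (7). For an absolute $c'>0$, we obtain
$$\mathbb P(\|\mathcal Rf\|_*\ge t)\ge c'\kappa^2\qquad\text{whenever }t<c'\kappa\,\mathcal N(a). \tag{8}$$
By (i) and (8), $\mathcal Rf\in\mathrm{BMOA}$ a.s. exactly when $\mathcal N(a)<\infty$.

Let $a^{\ge H}$ be the restriction of $a$ to $\{n:\lambda_n\ge H\}$. For $h\ge H$ we have $\Phi_h(a^{\ge H})=\Phi_h(a)$. For $h<H$, each block of length $h$ meets at most two blocks of length $H$. So for $b$ supported on $\{n:\lambda_n\ge H\}$,
$$\mathrm F_h(b)^2\le2\sum_{i,j\ge1}\Big(\sum_{I_j(h)\cap I_i(H)}|b_n|\Big)^2\le2\,\mathrm F_H(b)^2.$$
Hence
$$\sup_{h\ge H}\Phi_h(a)\le\Phi(a^{\ge H})\le\sqrt2\,\sup_{h\ge H}\Phi_h(a). \tag{9}$$
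Since $a-a^{\ge H}$ is finitely supported, (ii) follows.

By (9), the condition in (iii) is equivalent to $\mathcal N(a^{\ge H})\to0$. If it holds, then by (i) a subsequence of the partial sums converges a.s. to $\mathcal Rf$ in norm. Conversely, suppose $\mathcal Rf\in\mathrm{VMOA}$ a.s. Then $\|\mathcal R(f-K_Rf)\|_*\to0$ in probability, so (8) forces $\mathcal N(a-a^{(R)})\to0$. Since $|a^{\ge R}|\le|a-a^{(R)}|$, the condition holds. ∎

**A dual form of the criterion.** We have
$$\Phi_h(a)^2=\inf_b\ \sup_{Q\text{ dissociated}}\ \sum_{n\in Q}b_n,$$
where $b\ge0$ ranges over sequences with $\sum_{n\in I_j(h)}|a_n|^2/b_n\le1$ for all $j\ge1$, and $0/0=0$.

Indeed, Cauchy–Schwarz and its equality case give $\mathrm F_h(a\sqrt w)^2=\inf_b\sum b_nw_n$. This proves "$\le$". For finitely supported $a$, the minimax theorem gives equality. In general, if $\Phi_h(a)<\infty$, take a pointwise limit point of nearly optimal sequences $b$ for the truncations of $a$. These are uniformly bounded because singletons are dissociated.

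## 7. Proofs of the corollaries

**Proof of Corollary 2.** We start with a counting argument of the kind Erdős used for distinct subset products. Let $Q\subset[2,x]$ be dissociated, with $|Q|=k$ and with all prime factors at most $y$. Write $\prod_{n\in Q}n=\prod p^{\nu_p}$. The subset products are distinct divisors of this number, so $2^k\le\prod(1+\nu_p)$.

Since $\nu_p\le x^2$, the primes $p\le\sqrt x$ contribute a factor $e^{O(\sqrt x)}$. For the other primes, $\sum\nu_p\le k$ and $1+\nu_p\le4e^{\nu_p/4}$. Thus $2^k\le e^{O(\sqrt x)}4^{\pi(y)}e^{k/4}$, which gives
$$k\lesssim\sqrt x+\pi(y). \tag{10}$$

We deduce that, for $w\in\mathcal W$ and $x\ge2$,
$$\sum_{n\le x}w_n\lesssim\frac x{\log x},\qquad\sum_{n\le x}\sqrt{w_n}\lesssim\frac x{\log x}. \tag{11}$$
The first bound is (10) with $y=x$. The second corresponds to Halász's classical estimate for $\sum_{n\le x}\pm n^{it}$. To prove it, use $\sum_{n\in A}\sqrt{w_n}\le\sqrt{|A|q(A)}$.

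For $y=2^{-l}x\ge x^{2/3}$, let $A_l$ consist of the $n\le x$ whose largest prime factor lies in $(y/2,y]$. Then
$$|A_l|\le2x\pi(y)/y\lesssim x/\log x,\qquad q(A_l)\lesssim2^{-l}x/\log x.$$
These classes contribute $O(x/\log x)$ in total. The remaining integers form a set with $q\lesssim x^{2/3}$, so they contribute $O(x^{5/6})$. This proves (11).

(a) Each $I_j(h)$ lies in an interval $[x,x^2)$. By (11), $\sum_{2^k\le n<2^{k+1}}w_n/n\lesssim1/k$, and so $\sum_{I_j(h)}w_n/n\lesssim1$. Cauchy–Schwarz gives
$$\Phi_h(a)^2\lesssim\sum_{\log n\ge h}n|a_n|^2\to0.$$

Now let $\omega_n=o(n)$. Choose $x_k\ge2$ with $x_{k+1}\ge x_k^2$ and $\omega_n\le8^{-k}n$ for $n\ge x_k$. Put $a_p=2^k/p$ for primes $p\in[x_k,x_k^2)$, and $a_n=0$ otherwise. Finite sets of primes are dissociated. By Mertens' theorem, $\sum\omega_n|a_n|^2\lesssim\sum2^{-k}<\infty$, while $\Phi_{\log x_k}(a)\gtrsim2^k$.

(b) Let $a'$ be the restriction of $a$ to the primes. For $k\ge2$, monotonicity, (11) and Chebyshev's estimates give
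$$\sum_{2^k\le n<2^{k+1}}|a_n|\sqrt{w_n}\lesssim|a_{2^k}|\frac{2^k}k\lesssim\sum_{2^{k-1}\le p<2^k}|a_p|. \tag{12}$$
Let $h\ge3$, and sum (12) over the dyadic blocks meeting $I_j(h)$. All primes that occur lie in $I_{2j-1}(h/2)\cup I_{2j}(h/2)\cup I_{2j+1}(h/2)$. Since finite sets of primes are dissociated, we get
$$\mathrm F_h(a')\le\Phi_h(a)\lesssim\mathrm F_{h/2}(a').$$
If $\mathrm F_h(a')=O(1)$, then (12) also gives $a_n=O(n^{-1}\log n)$, so $a\in\ell^2$. Theorem 1 now gives the criterion.

For $a_n=1/n$, Mertens' theorem gives $\sum_{p\in I_j(h)}1/p=\log(1+1/j)+O(1/(jh))$. So $\mathrm F_h(a')$ has a finite positive limit as $h\to\infty$. ∎

**Proof of Corollary 3.** Let $\lambda_n=n$ and $\mu_j=\sum_{n\in I_j(h)}|a_n|^2$. By Cauchy–Schwarz and linearity in $w$,
$$\Phi_h(a)^2\le\sup_{Q\text{ dissociated}}\sum_j\mu_j|Q\cap I_j(h)|.$$
Pair the elements of $Q$ within each block, leaving at most one unpaired element per block. Suppose there are $m$ pairs in total. Choosing one element from each pair gives $2^m$ distinct integer sums in an interval of length $mh$. So $2^m\le mh+1$, and $m\lesssim\log(2+h)$. Therefore
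$$\Phi_h(a)^2\le\sum_{n\ge h}|a_n|^2+C\log(2+h)\sup_j\mu_j.$$
Each $I_j(h)$ meets at most two dyadic blocks, and their indices $k$ satisfy $2^{k+1}>h$. Hence
$$\Phi_h(a)^2\lesssim\sum_{n\ge h}|a_n|^2+\sup_{2^{k+1}>h}(k+1)\sigma_k^2.$$
This proves sufficiency for both spaces.

For necessity, put $a_1=\sigma_0$. For $k\ge1$, put $a_n=\sigma_k/\sqrt k$ on the dissociated set $\{2^k+2^i:0\le i<k\}$, and let $a_n=0$ elsewhere. Then $\|a\|_2^2=\sum\sigma_k^2$ and $\Phi_{2^k}(a)\ge\sqrt k\,\sigma_k$. Apply Theorem 1. ∎

**Proof of Corollary 4.** By the theorems of Nehari and Fefferman, $\|(c_{i+j+1})_{i,j\ge0}\|\asymp\|\sum_{n\ge1}c_nz^n\|_*$; see [11, §1]. Apply Theorem 1(i). ∎

**Proof of Corollary 5.** Let $F=\mathcal Rf$, and let $\tilde F$ be built from an independent copy $\tilde X$ of $X$. For each $t>0$, countably many balls of radius $t$ cover the separable set. One of them contains $F$ with positive probability, so $\mathbb P(\|F-\tilde F\|_*\le2t)>0$.

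The distance from $F-\tilde F$ to VMOA is a tail random variable, so it is a.s. constant. By the previous paragraph, this constant is $0$. The variables $(X_n-\tilde X_n)/2$ satisfy (1) with $\kappa/2$. So Theorem 1(iii) shows that $a$ satisfies the VMOA criterion, and hence $F\in\mathrm{VMOA}$ a.s.

Finally, use the construction in the proof of Corollary 3, with $\sigma_k^2=1/k$ when $k$ is a power of $2$ and $\sigma_k=0$ otherwise. The resulting random power series is a.s. in $\mathrm{BMOA}\setminus\mathrm{VMOA}$. It therefore cannot lie a.s. in any fixed separable subspace of BMOA. ∎
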